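\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{dsfont}
\usepackage{tikz}
\usepackage[colorlinks,allcolors=blue!60!black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\let\P\relax\DeclareMathOperator{\P}{\mathbb{P}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\F{\mathcal{F}}
\def\B{\mathcal{B}}
\def\cP{\mathcal{P}}
\def\dd{\mathsf{d}}
\def\diffd{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Tunnelling between fitness peaks in\\ branching Brownian motion with selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
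We study $N$-particle branching Brownian motion in $\R^d$, with removal of the least fit particle, for a confining fitness function with several peaks. The associated free boundary problem can then have several steady states. We prove that the particle system leaves a stable steady state after a time $\exp((\Gamma+o(1))\sqrt N)$, where $\Gamma$ is the total width of the valleys separating it from a better region. The depth of the valleys plays no role. We verify stability for all non-degenerate steady states in dimension one, and for peaks with spherical level sets in any dimension. For such peaks we also prove a strong selection principle: the stationary distribution concentrates on the steady state with the highest minimal fitness, which need not lie on the highest peak. For peaks of arbitrary shape, we determine the exponent and the selected peak in the limit of small mutations.
\end{abstract}

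\section{Introduction and main results}

Let $\F:\R^d\to\R$, $d\ge1$, be a fitness function. In the $N$-BBM, $N$ particles move in $\R^d$ as independent Brownian motions with generator $\Delta$. Each gives birth at rate $1$ to a child at its own position, and each birth is followed at once by the removal of the particle of lowest fitness. We assume throughout that
\begin{equation}\label{A}
\begin{gathered}
\F\in C^2 \text{ has bounded second derivatives and Lebesgue-null level sets,}\\
\F(x)\to-\infty\ \text{ and }\ \|\nabla\F(x)\|\to\infty\ \text{ as }\|x\|\to\infty .
\end{gathered}\tag{A}
\end{equation}
The choice $\F(x)=-\|x\|^2$ gives the \emph{Brownian bees}. We write
\[
\Omega_a=\{\F>a\},\qquad K_a=\{\F\ge a\},
\]
and we let $\mu^N_t$ be the empirical probability measure of the particles at time $t$. The equation proposed by Berestycki, Brunet, Nolen and Penington \cite{BBNP1} for its large $N$ limit is a free boundary problem for a density $u$ and a level $\ell(t)$:
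\begin{equation}\label{fbp}
\partial_tu=\Delta u+u\ \text{ in }\Omega_{\ell(t)},\qquad u=0\ \text{ outside }\Omega_{\ell(t)},\qquad \int_{\R^d}u(x,t)\,\diffd x=1 .
\end{equation}
For the Brownian bees, \eqref{fbp} has one steady state, which attracts every solution \cite{BBNP1} and describes the stationary distribution of the particles \cite{BBNP2}. When $\F$ has several peaks there can be several steady states. This raises two questions that \eqref{fbp} cannot answer alone. How long does the population stay on a peak, and on which peak does it end up?

Let $\lambda(C)$ be the principal Dirichlet eigenvalue of $-\Delta$ in an open set $C$. Suppose that $\ell$ is a regular value of $\F$ and that exactly one connected component $D$ of $\Omega_\ell$ has $\lambda(D)=1$. Let $U$ be the principal eigenfunction of $D$, extended by zero and normalised to have integral $1$. Then $(U,\ell)$ solves \eqref{fbp}, and we reserve the name \emph{steady state} for non-degenerate stationary solutions of this kind. Any other component $C$ of $\Omega_\ell$ is called \emph{viable} if $\lambda(C)<1$ and \emph{barren} if $\lambda(C)>1$. Let $V$ be the union of the viable components. If $V\ne\emptyset$, define
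\begin{equation}\label{Gamma}
\Gamma=\min\sum_{l=1}^k\dist(C_{l-1},C_l)\in(0,\infty),
\end{equation}
where the minimum is over all finite sequences of components of $\Omega_\ell$ with $C_0=D$ and $C_k$ viable. Thus $\Gamma$ is the length of the shortest route from $D$ to $V$ when only the parts below level $\ell$ are counted.

Fix a metric $\dd$ for weak convergence of probability measures on the one-point compactification of $\R^d$. We call the steady state \emph{stable} if no other solution that is defined for all $t\le0$ and gives no mass to $V$ stays close to $U$; see Section~\ref{sec:fbp} for the precise definition. We say that the particle system \emph{starts from $U$} if all particles are initially in $\overline D$ and $\mu^N_0\to U$. Our first result gives the lifetime of a steady state.

\begin{thm}\label{thm:exit}
Let the $N$-BBM start from a stable steady state $U$. For $\delta>0$ sufficiently small, let $T_\delta=\inf\{t\ge0:\dd(\mu^N_t,U)\ge\delta\}$.
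\begin{itemize}
\item If $V\ne\emptyset$, then
\[
\frac{\log T_\delta}{\sqrt N}\to\Gamma\qquad\text{in probability as }N\to\infty .
\]
\item If $V=\emptyset$, then $\P(T_\delta\ge e^{cN})\to1$ for some $c>0$.
\end{itemize}
When $d=1$, every steady state is stable.
\end{thm}

Our second result concerns the long-time behaviour. Let $R_\infty$ be the radius of a ball with principal eigenvalue $1$. We say that $\F$ has \emph{round peaks} if there are levels $\ell_0<\ell_1<\dots<\ell_m$, $m\ge1$, and steady states $(U_j,\ell_j)$, $1\le j\le m$, whose domains $D_j$ are balls, such that
\begin{equation}\label{R}
\begin{gathered}
\text{for every $a>\ell_0$, the components of $\Omega_a$ that contain none of $D_1,\dots,D_m$}\\
\text{are finitely many balls, with radii less than $R_\infty$ and disjoint closures.}
\end{gathered}\tag{R}
\end{equation}
The balls around a peak need not be concentric, and \eqref{R} says nothing about the landscape below $\ell_0$. In dimension one, \eqref{R} holds with $m=1$ whenever there is a steady state with $V=\emptyset$ and $\F$ has no local minimum above its level. We write $V_j$ and $\Gamma_j$ for the objects associated with $U_j$. Note that $V_m=\emptyset$.

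\begin{thm}\label{thm:select}
Suppose that $\F$ has round peaks. Then $U_1,\dots,U_m$ are stable, and the following hold.
\begin{itemize}
\item Let $\pi^N$ be the unique stationary distribution of the $N$-BBM. Under $\pi^N$, the empirical measure converges in probability to $U_m$ as $N\to\infty$.
\item Let the $N$-BBM start from $U_i$, with $i<m$. For $\delta>0$ sufficiently small, let $S_\delta$ be the first time at which $\dd(\mu^N_t,U_j)\le\delta$ for some $j>i$. Then $N^{-1/2}\log S_\delta\to\Gamma_i$ in probability. Moreover, for any $\gamma>\max_{i\le j<m}\Gamma_j$ there is $c>0$ such that
\[
\P\Big(\dd(\mu^N_t,U_m)<\delta\ \text{ for all }t\in\big[e^{\gamma\sqrt N},e^{cN}\big]\Big)\to1 .
\]
\end{itemize}
\end{thm}

For example, suppose that $\F(x)=f_j(\|x-c_j\|)$ on disjoint balls of radius $R>R_\infty$ centred at $c_1,\dots,c_m$, with $f_j'<0$ on $(0,R)$. If $\F$ has no other local maxima and the numbers $\ell_j=f_j(R_\infty)$ are distinct regular values, then $\F$ has round peaks. The selected peak maximises $f_j(R_\infty)$, so a broad peak can be preferred to a taller and narrower one.

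Our third result needs no assumption on stability or on the shape of the peaks. It concerns the fitness function $\F(\epsilon\,\cdot)$. After rescaling space, this is the same as keeping $\F$ and giving the particles the generator $\epsilon^2\Delta$.

\begin{thm}\label{thm:small}
Suppose that $\F$ has finitely many critical points, with distinct values, and let $p_*$ be its global maximum. For every $\eta>0$ there is $\epsilon_0>0$ such that, for each fixed $\epsilon\in(0,\epsilon_0]$, the $N$-BBM with fitness $\F(\epsilon\,\cdot)$ has the following properties with probability tending to $1$ as $N\to\infty$.
\begin{itemize}
\item Under the stationary distribution, at least $(1-\eta)N$ particles are within $\eta/\epsilon$ of $p_*/\epsilon$.
\item Let $p\ne p_*$ be a local maximum, and start all particles at $p/\epsilon$. The first time $T$ at which all particles have fitness greater than $\F(p)$ satisfies
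\[
\Big|\frac{\epsilon\log T}{\sqrt N}-\dist\big(p,\{\F>\F(p)\}\big)\Big|\le\eta .
\]
\end{itemize}
\end{thm}

We do not prove stability for peaks of general shape when $d\ge2$, so in that case it remains a hypothesis of Theorem~\ref{thm:exit}. When several better peaks are available, we also do not determine which is reached first.

\subsection*{Motivation and related works}

Branching systems with selection of the $N$ fittest particles were proposed as models of evolution by Brunet, Derrida, Mueller and Munier \cite{BDMM}. For $\F(x)=x$ in dimension one, the hydrodynamic limit was obtained in \cite{DMFPSL,BBP}. Berestycki and Tough \cite{BT} proved the strong selection principle for that model: the stationary distribution seen from the leftmost particle converges to the minimal travelling wave. N.~Berestycki and Zhao \cite{BZ} introduced the model with a general fitness function on $\R^d$, analysed the linear and Euclidean cases, and asked about the long-term behaviour for other choices. Beckman \cite{Beck} constructed a stationary distribution in a moving frame when the fitness is the sum of a linear and a periodic function. Atar \cite{Atar2} proved a hydrodynamic limit with general fitness for a related model of motionless particles with non-local births.

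Our starting point is the pair of papers \cite{BBNP1,BBNP2}. They show that the limits $N\to\infty$ and $t\to\infty$ commute for the Brownian bees, and \cite{BBNP1} raises the problem of fitness functions without spherical symmetry. By Theorems~\ref{thm:exit} and~\ref{thm:select}, the two limits fail to commute as soon as $m\ge2$. Informally:
\begin{center}
\begin{tikzpicture}[b/.style={draw,rounded corners,outer sep=2pt}]
\node[b] (a) at (0,0) {$N$-BBM started from $U_i$};
\node[b] (b) at (5,0.8) {$u(\cdot,t)=U_i$};
\node[b] (c) at (5,-0.8) {$\pi^N$};
\node[b] (d) at (9,0.8) {$U_i$};
\node[b] (e) at (9,-0.8) {$U_m$};
\draw[->] (a) -- node[above,sloped] {\small$N\to\infty$} (b);
\draw[->] (a) -- node[below,sloped] {\small$t\to\infty$} (c);
\draw[->] (b) -- node[above] {\small$t\to\infty$} (d);
\draw[->] (c) -- node[below] {\small$N\to\infty$} (e);
\end{tikzpicture}
\end{center}
To our knowledge, neither the transition times nor the large $N$ limit of $\pi^N$ had been determined for a fitness function with more than one peak.

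The scale $\sqrt N$ has a simple explanation. A lone particle in a valley is removed at the next birth anywhere in the population. The probability that it crosses a valley of width $w$ in time $t$ is therefore about $\exp(-Nt-w^2/4t)$, and the maximum over $t$ is $\exp(-w\sqrt N)$. Sasorov, Vilenkin and Smith \cite{SVS} used this picture of a single runaway particle to predict, non-rigorously, the upper tail of the radius of the Brownian bees; see Remark~\ref{rmk:bees}. Our main task is to exclude every cheaper route. The population might lower its minimal fitness collectively, or other particles might enter the valley and be removed in place of the one that crosses. The comparison principle for radial distribution functions, on which \cite{BBNP1,BBNP2} rely, is not available.

Valley crossing has been studied in many other models. When a whole population must drift across the valley, the waiting time is exponential in its size \cite{Lande}; see \cite{BSR} for exponentially long exit times in a measure-valued model with competition. On discrete trait spaces, valleys can be crossed by short-lived mutant lineages, and their width is known to be decisive \cite{vNC}. Rigorous results in that setting include \cite{BCS,EK}. The preference for broad peaks is known in biology as survival of the flattest \cite{Wilke}.

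Section~\ref{sec:fbp} gives a weak form of \eqref{fbp} and states the two results about it that we need. These are proved in Section~\ref{sec:ancient}, using tools collected in Section~\ref{sec:tools}. Theorems~\ref{thm:exit}, \ref{thm:select} and~\ref{thm:small} are proved in Sections~\ref{sec:exit}, \ref{sec:select} and~\ref{sec:small}. Constants $c,C>0$ may change from line to line and never depend on $N$.

\section{The free boundary problem}\label{sec:fbp}

Let $\cP$ be the compact space of probability measures on $\R^d\cup\{\infty\}$. We set $\F(\infty)=-\infty$, extend compactly supported functions by $0$ at $\infty$, and identify densities with measures. For $\mu\in\cP$, let
\[
\ip\mu\varphi=\int\varphi\,\diffd\mu,\qquad L(\mu)=\min_{\operatorname{supp}\mu}\F\in[-\infty,\infty).
\]
Since $L(\mu)<a$ if and only if $\mu(\F<a)>0$, the function $L$ is upper semicontinuous. The fitness of the least fit particle is $L^N_t=L(\mu^N_t)$.

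Following an idea of Atar \cite{Atar1}, we replace the boundary condition in \eqref{fbp} by a measure that records where mass is removed. A \emph{solution} on an interval $I$ is a continuous map $u:I\to\cP$, together with a measurable map $\beta:I\to\cP$, such that
\begin{align}
&\ip{u_t}\varphi-\ip{u_s}\varphi=\int_s^t\big(\ip{u_r}{\Delta\varphi+\varphi}-\ip{\beta_r}\varphi\big)\,\diffd r
&&\text{for $s<t$ and $\varphi\in C_c^2(\R^d)$,}\label{weak}\\
&\beta_t\big(\Omega_{L(u_t)}\big)=0&&\text{for almost every $t$.}\label{order}
\end{align}
We shall not need uniqueness of solutions. A solution is \emph{ancient} if $I=(-\infty,0]$ and \emph{entire} if $I=\R$. It \emph{charges} a set $A$ if $u_t(A)>0$ for some $t$.

A steady state $U$ is a constant solution, with $\beta=\|\nabla U\|\,\diffd S$ on $\partial D$. We call it \emph{stable} if there is $\delta_0>0$ such that $U$ is the only ancient solution which does not charge $V$ and satisfies $\dd(u_t,U)\le\delta_0$ for all $t\le0$. The set $V$ is excluded because a small mass placed there grows exponentially.

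\begin{thm}\label{thm:stable}
Let $(U,\ell)$ be a steady state. Suppose that, for some $\eta>0$ and all $a\in[\ell,\ell+\eta]$, every component of $\Omega_a$ that is not contained in $V$ is a ball. Then $U$ is stable. In particular, every steady state is stable when $d=1$.
\end{thm}

For round peaks, an entire solution converges to the best steady state whose domain it charges. We use this in the following form.

\begin{thm}\label{thm:entire}
Suppose that $\F$ has round peaks. Then $U_1,\dots,U_m$ are stable. Let $0\le i<m$, and let $u$ be an entire solution which satisfies $L(u_0)>\ell_i$ or charges one of $D_{i+1},\dots,D_m$. Then $u_t\to U_j$ as $t\to\infty$, for some $j>i$.
\end{thm}

\section{Toolbox}\label{sec:tools}

\subsection{Level sets}\label{sec:level}

By \eqref{A}, the regular values of $\F$ form an open set. If $\ell$ is one of them, then $\Omega_\ell$ has finitely many components, with disjoint closures. For $a$ near $\ell$, the gradient flow provides a diffeomorphism from $\Omega_\ell$ onto $\Omega_a$ which is $C^1$-close to the identity. The components therefore correspond to one another and vary continuously with $a$ in the Hausdorff distance. Their eigenvalues are also continuous in $a$.

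We call a compact set \emph{thin} if it has a bounded open neighbourhood $O$ with $\lambda(O)>1$. The closure of a barren component is thin, and so is the corresponding component of $K_a$ for $a$ near $\ell$. The principal eigenfunctions of the components of $O$ give a smooth function $\psi$ such that
\begin{equation}\label{thin}
\psi>0\quad\text{and}\quad\Delta\psi+\psi\le-c\psi\qquad\text{in a neighbourhood of the thin set.}
\end{equation}

\subsection{Solutions and approximate solutions}

Let $W$ be a Brownian motion with generator $\Delta$, and let $P_t$ be its semigroup.

\begin{lem}\label{lem:basic}
Let $u$ be a solution and let $a\in\R$.
\begin{enumerate}
\item[(a)] For $s<t$ we have $u_t\le e^{t-s}P_{t-s}u_s$ on $\R^d$. In particular $u_t$ has a bounded density on $\R^d$, and $L(u_t)\ge a$ implies $u_t(\Omega_a)=1$.
\item[(b)] Let $C$ be a component of $\Omega_a$ with $u_s(C)>0$. If $L(u_r)\le a$ for $r\in[s,t]$, then $u$ is smooth and positive on $C\times(s,t)$. If $\lambda(C)<1$, then $L(u_r)\le a$ cannot hold on all of $[s,\infty)$.
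\end{enumerate}
\end{lem}

\begin{proof}
By approximation, \eqref{weak} extends to the time-dependent test function $e^{t-r}P_{t-r}\varphi$. Taking $\varphi\ge0$ and dropping the term in $\beta$ gives (a), since level sets are null. In (b), $u$ is a non-negative distributional solution of $\partial_tu=\Delta u+u$ in $C$, by \eqref{order}. It is therefore smooth, and it dominates the solution with the same data at time $s$ and zero boundary values on $\partial C$. That solution is positive, and its mass tends to infinity if $\lambda(C)<1$.
\end{proof}

Fix a sequence $(\varphi_k)$ which is dense in $C^2_c(\R^d)$ for the $C^2$ norm. An \emph{$n$-solution} is a right-continuous path $u$ in $\cP$, together with a measurable path $\beta$ in $\cP$, which satisfies \eqref{order}, and which satisfies \eqref{weak} with an error of at most $1/n$ whenever $\varphi\in\{\varphi_1,\dots,\varphi_n\}$ and $t-s\le n$. A solution is an $n$-solution for every $n$.

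\begin{lem}\label{lem:compact}
\begin{enumerate}
\item[(a)] Let $u^n$ be $n$-solutions on closed intervals whose endpoints converge to those of $I$. Then a subsequence converges locally uniformly to a solution $u$ on $I$. An open set charged by no $u^n$ is not charged by $u$. If $\beta^n_t(O)=0$ for an open set $O$, all $n$ and a.e.\ $t$, then $\beta_t(O)=0$ for a.e.\ $t$.
\item[(b)] For each $n$ there is $c_n>0$ such that the event
\[
\mathcal G_n=\big\{\mu^N\text{ is an $n$-solution on }[0,e^{c_nN}]\big\}
\]
has probability tending to $1$ as $N\to\infty$, uniformly in the initial configuration.
\end{enumerate}
\end{lem}

\subsection{The particle system}

We use the standard coupling with a branching Brownian motion without selection, as in \cite{BBNP2}. The particles of the $N$-BBM are blue. A removed particle turns red and continues to move and to have red children. A parent keeps its identity when it gives birth, and the child is the one removed if the two are tied for lowest fitness. Births of blue particles form a Poisson process of rate $N$. A particle removed at time $t$ has fitness $L^N_{t-}$, and $L^N_{t-}\le L^N_t$. We count each particle among its own descendants.

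\begin{lem}\label{lem:pi}
For $N\ge2$, the $N$-BBM has a unique stationary distribution $\pi^N$. Writing $\B(R)=\{\|x\|<R\}$, we have
\[
\lim_{R\to\infty}\ \sup_{N\ge2}\ \pi^N\big(\text{no particle is in }\B(R)\big)=0 .
\]
\end{lem}

Lemmas~\ref{lem:compact} and~\ref{lem:pi} are proved in the Appendix, Section~\ref{appendix}.

\section{Proof of Theorems \ref{thm:stable} and \ref{thm:entire}: Ancient and entire solutions}\label{sec:ancient}

\subsection{The mass in a ball}

Let $B$ be an open ball of radius $r\le R_\infty$. Let $\phi_1,\phi_2,\dots$ be its radial Dirichlet eigenfunctions, with eigenvalues $1+\gamma_k$. Then $0\le\gamma_1<\gamma_2<\cdots$ and $\gamma_k\sim(\pi k/r)^2$, and $\gamma_1=0$ exactly when $r=R_\infty$. We normalise $\phi_k$ to have inward normal derivative $1$ on $\partial B$, and extend it by zero. The identities of Green and Rellich give
\[
\int_B\phi_k=\frac{|\partial B|}{1+\gamma_k},\qquad\int_B\phi_k^2=\frac{r|\partial B|}{2(1+\gamma_k)},
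\]
and hence
\begin{equation}\label{expand}
\mathds 1_B=\frac2r\sum_{k\ge1}\phi_k\qquad\text{in }L^2 .
\end{equation}

\begin{lem}\label{lem:modes}
Let $u$ be an ancient solution with $\beta_t(B)=0$ for a.e.\ $t$, and let $h_k(t)=\ip{u_t}{\phi_k}$. There is a non-negative measure $\xi$ on $(-\infty,0]$, without atoms and independent of $k$, such that
\[
\diffd h_k=-\gamma_kh_k\,\diffd t+\xi(\diffd t).
\]
On a time interval where $u$ is continuous near $\partial B$, we have $\xi(\diffd t)=\big(\int_{\partial B}u_t\,\diffd S\big)\diffd t$. Moreover,
\begin{equation}\label{modes}
u_t(B)=\frac2r\sum_{k\ge1}h_k(t),\qquad\text{and}\qquad h_k(t)=\int_{-\infty}^te^{-\gamma_k(t-s)}\,\xi(\diffd s)\quad\text{if }\gamma_k>0 .
\end{equation}
\end{lem}

\begin{proof}
As distributions, $\Delta\phi_k+\phi_k=-\gamma_k\phi_k+S$, where $S$ is surface measure on $\partial B$. Apply \eqref{weak} to $\phi_k*\varrho_\epsilon$, where $\varrho_\epsilon\ge0$ is a mollifier, and let $\epsilon\to0$. We have $\phi_k*\varrho_\epsilon\to\phi_k$ uniformly, and $\ip{\beta_t}{\phi_k}=0$ for a.e.\ $t$. Therefore
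\[
h_k(t)-h_k(s)+\gamma_k\int_s^th_k(t')\,\diffd t'=\lim_{\epsilon\to0}\int_s^t\ip{u_{t'}}{S*\varrho_\epsilon}\,\diffd t' .
\]
The right hand side is non-negative and independent of $k$, and the left hand side is continuous in $s$ and $t$. This defines $\xi((s,t])$. The first formula in \eqref{modes} follows from \eqref{expand}, since $u_t$ has a bounded density. The second follows because $h_k$ is bounded.
\end{proof}

The next lemma replaces the comparison principle. It says that a population cannot be confined to a collection of small balls, even for an instant, if it has never lost mass inside them.

\begin{lem}\label{lem:balls}
Let $B$ be a finite union of open balls $B_i$, with radii $r_i<R_\infty$ and disjoint closures. There is no ancient solution such that $u_0(B)=1$ and $\beta_t(B)=0$ for a.e.\ $t$.
\end{lem}

\begin{proof}
Suppose that there is one. Apply Lemma~\ref{lem:modes} to each $B_i$, let $\tilde\xi_i$ be the image of the resulting measure under $t\mapsto-t$, and set $G_i(s)=\frac2{r_i}\sum_ke^{-\gamma_{i,k}s}$. All the $\gamma_{i,k}$ are positive, so \eqref{modes} gives
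\begin{equation}\label{volterra}
u_{-t}(B)=\sum_i\int_t^\infty G_i(s-t)\,\tilde\xi_i(\diffd s),\qquad t\ge0 .
\end{equation}
In particular, $\nu(\diffd s)=\sum_iG_i(s)\,\tilde\xi_i(\diffd s)$ is a probability measure on $(0,\infty)$. We bound $\nu((0,t])$ from both sides.

For $s\le1$ we have $G_i(s)\le Cs^{-1/2}$ and $-G_i'(s)\ge cs^{-3/2}$, because $\gamma_{i,k}$ is of order $k^2$. For all $s$ we have $-G_i'\ge\gamma_{i,1}G_i$. Hence $-G_i'(s)\ge cG_i(s)/s$ for all $s>0$. Since $G_i$ is convex, it follows that $G_i(s-t)\ge(1+ct/s)G_i(s)$ for $s>t$. Inserting this in \eqref{volterra} and using $u_{-t}(B)\le1$, we obtain
\begin{equation}\label{nulower}
c\int_t^\infty\frac{\nu(\diffd s)}s\le\frac{\nu((0,t])}t .
\end{equation}

Now start $W$ with law $u_{-t}$, keeping it at $\infty$ if it starts there, and let $\tau=\inf\{s\ge0:W_s\notin B\}$. By \eqref{expand}, for $x\in B_i$,
\[
\P_x(\tau>t)=\frac2{r_i}\sum_ke^{-(1+\gamma_{i,k})t}\phi_{i,k}(x).
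\]
Together with \eqref{modes}, this gives $\nu((t,\infty))=e^t\P(\tau>t)$. By Lemma~\ref{lem:basic}(a), $1=u_0(B)\le e^t\P(W_t\in B)$, so $\P(W_t\notin B)\le t$. The balls are convex and at positive distance from one another, so for small $t$ we have $\P_x(W_s\notin B)\ge1/3$ for all $x\notin B$ and $s\le t$. The strong Markov property then gives $\P(\tau\le t)\le3t$. We conclude that $\nu((0,t])\le3t$ for small $t$.

By \eqref{nulower}, the integral $\int_0^\infty s^{-1}\nu(\diffd s)$ is therefore finite. But then
\[
\frac{\nu((0,t])}t\le\int_0^t\frac{\nu(\diffd s)}s\to0\qquad\text{as }t\to0,
\]
and \eqref{nulower} shows that the integral is zero. This is impossible for a probability measure on $(0,\infty)$.
\end{proof}

\begin{lem}\label{lem:ceiling}
Let $u$ be an ancient solution, and suppose that $a=\sup_{t\le0}L(u_t)>-\infty$. Then the components of $\Omega_a$ charged by $u$ cannot form a finite, possibly empty, family of balls with radii less than $R_\infty$ and disjoint closures.
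\end{lem}

\begin{proof}
Suppose that they do, and let $B$ be their union. Choose $t_n\le0$ with $L(u_{t_n})\to a$. By Lemma~\ref{lem:compact}(a), a subsequence of the translates $u_{t_n+\cdot}$ converges to an ancient solution $v$. It removes no mass in $\Omega_a$, and it does not charge the open set $\Omega_a\setminus B$. Upper semicontinuity gives $L(v_0)\ge a$, so $v_0(B)=v_0(\Omega_a)=1$ by Lemma~\ref{lem:basic}(a). This contradicts Lemma~\ref{lem:balls}.
\end{proof}

\subsection{Identification of the steady state}

\begin{lem}\label{lem:rigid}
Let $(U,\ell)$ be a steady state whose domain $D$ is a ball. Let $u$ be an ancient solution which does not charge $V$, with $\beta_t(D)=0$ for a.e.\ $t$ and $\inf_{t\le0}\ip{u_t}U>0$. Then $u_t=U$ for all $t\le0$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:modes} to $D$, for which $\gamma_1=0$, and let
\[
H(t)=\frac2{R_\infty}h_1(t)=\frac{\ip{u_t}U}{\ip UU}.
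\]
Then $H$ is non-decreasing, and $H\le1$ by \eqref{modes}.

Suppose first that $H$ is constant, so that $\xi=0$. If $L(u_t)<\ell$ for some $t$, then $L(u_s)\le a<\ell$ for all $s$ in an interval. By Lemma~\ref{lem:basic}(b), $u$ is then smooth and positive near $\partial D$, which contradicts $\xi=0$. Hence $u_t$ is carried by $D$ and the barren components.

For a barren component $C$, take $\psi\ge0$ in $C_c^2$ which satisfies \eqref{thin} near $\overline C$ and vanishes near the other components. Then $\frac{\diffd}{\diffd t}\ip{u_t}\psi\le-c\ip{u_t}\psi$. Since $\ip{u_t}\psi$ is bounded as $t\to-\infty$, it is zero. Thus $u_t(D)=1$.

Test functions supported outside $\overline D$ now show that $\beta_t(\R^d\setminus\partial D)=0$ for a.e.\ $t$. Let $\phi$ be any Dirichlet eigenfunction of $D$, radial or not, with eigenvalue $\lambda>1$. Using a $C_c^2$ extension of $\phi$ in \eqref{weak} gives $\frac{\diffd}{\diffd t}\ip{u_t}\phi=(1-\lambda)\ip{u_t}\phi$, so $\ip{u_t}\phi=0$ by boundedness. Therefore $u_t=U$.

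In general, any limit of the translates $u_{t_n+\cdot}$ with $t_n\to-\infty$ satisfies the hypotheses and has constant $H$, so it equals $U$. Hence $H(-\infty)=1$. Since $H$ is non-decreasing and at most $1$, it is constant, and the first case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Decrease $\eta$ so that $[\ell,\ell+\eta]$ consists of regular values. Choose $\delta_0$ so that $\dd(\mu,U)\le\delta_0$ implies $L(\mu)\le\ell+\eta$ and $\ip\mu U\ge\frac12\ip UU$. Let $u$ be an ancient solution which stays within $\delta_0$ of $U$ and does not charge $V$, and let $a=\sup_tL(u_t)$. If $a>\ell$, each component of $\Omega_a$ charged by $u$ is a ball compactly contained in $D$ or in a barren component, so its radius is less than $R_\infty$. This contradicts Lemma~\ref{lem:ceiling}. Thus $a\le\ell$, so $\beta_t(D)=0$ for a.e.\ $t$, and Lemma~\ref{lem:rigid} gives $u=U$.
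\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
We claim that, for $0\le i\le m$ and any ancient solution $u$,
\begin{equation}\label{ceil}
u\text{ charges none of }D_{i+1},\dots,D_m\quad\Longrightarrow\quad L(u_t)\le\ell_i\ \text{ for all }t .
\end{equation}
Suppose instead that $a=\sup_tL(u_t)>\ell_i$. If a component of $\Omega_a$ contains some $D_j$, then $\ell_j\ge a$, so $j>i$. By Lemma~\ref{lem:basic}(b), that component is not charged, since $D_j$ is not. (An open set charged at time $0$ is also charged slightly earlier.) Now \eqref{R} contradicts Lemma~\ref{lem:ceiling}. This proves \eqref{ceil}.

The set $V_i$ is the union of the components of $\Omega_{\ell_i}$ that contain some $D_j$ with $j>i$. Hence \eqref{ceil} and Lemma~\ref{lem:rigid} show that $U_i$ is stable.

Let $u$ be an entire solution as in the statement, and let $j$ be the largest index for which $u$ charges $D_j$. By \eqref{ceil}, applied to the translates of $u$, this index exists, $j>i$, and $L(u_t)\le\ell_j$ for all $t$. So $\beta_t(D_j)=0$ for a.e.\ $t$, and $u$ does not charge $V_j$, by Lemma~\ref{lem:basic}(b). By Lemma~\ref{lem:modes}, $\ip{u_t}{U_j}$ is non-decreasing, and it has a positive limit. Lemma~\ref{lem:rigid} therefore applies to every limit of translates $u_{t_n+\cdot}$ with $t_n\to\infty$. Hence $u_t\to U_j$.
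\end{proof}

\section{Proof of Theorem \ref{thm:exit}: The exit time from a steady state}\label{sec:exit}

The estimates in the first two subsections hold for every $\F$ satisfying \eqref{A} and do not involve the free boundary problem.

\subsection{Upper bound on the crossing time}

For a level $b$ and a point $x\in\R^d$, let
\[
\rho_b(x)=\inf\Big\{\dist(x,C_1)+\sum_{l=2}^k\dist(C_{l-1},C_l)\Big\},
\]
where the infimum is over finite sequences of components of $\Omega_b$ with $\lambda(C_k)<1$.

\begin{prop}\label{prop:upper}
Let $Q\subset\R^d$ be compact and let $\gamma>\sup_Q\rho_b$. For $N$ large enough, and for every initial configuration with a particle in $Q$,
\[
\P\big(L^N_t>b\text{ for some }t\le N\big)\ge e^{-\gamma\sqrt N}.
\]
\end{prop}

\begin{proof}
Cover $Q$ by finitely many small balls. We may then assume that a tagged particle starts in a ball $A_0$, and that there are components $C_1,\dots,C_k$ of $\Omega_b$, with $\lambda(C_k)<1$, and closed balls $A_l',A_l\subset C_l$, such that
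\[
w_1+\dots+w_k<\gamma,\qquad\text{where }w_l=\sup\{\|x-y\|:x\in A_{l-1},\ y\in A'_l\}.
\]
For $l=1,\dots,k$ in turn, we require two things.
\begin{itemize}
\item During a time $t_l=w_l/(2\sqrt N)$, no blue particle gives birth and the tagged particle moves from $A_{l-1}$ to $A_l'$. The conditional probability of this is at least $c\exp(-Nt_l-w_l^2/4t_l)=c\exp(-w_l\sqrt N)$.
\item During the next unit of time, the tagged particle moves from $A_l'$ to $A_l$ without leaving $C_l$. The conditional probability of this is at least $c$.
\end{itemize}
Finally, we require that after a further time $N/2$ the tagged particle has more than $N$ descendants, of either colour, whose paths stayed in $C_k$ during this last stage.

The last requirement also has conditional probability at least $c$. Indeed, take a smooth subdomain of $C_k$ which contains $A_k$ and has principal eigenvalue $\lambda<1$, with eigenfunction $\phi$. Consider $e^{-(1-\lambda)t}\sum\phi(X_v(t))$, where the sum is over descendants $v$ that have stayed in the subdomain. This is a martingale, and it is bounded in $L^2$ by the many-to-two formula. The Paley--Zygmund inequality shows that there are at least $ce^{(1-\lambda)t}$ such descendants with probability at least $c$.

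For large $N$, all the requirements hold together with probability at least $e^{-\gamma\sqrt N}$, and they take a total time less than $N$. Suppose that they hold and that $L^N_t\le b$ throughout. Then no particle is ever removed in $\Omega_b$. So the tagged particle and all the descendants counted above are blue. This is impossible, since there are only $N$ blue particles.
\end{proof}

We use Proposition~\ref{prop:upper} through repeated \emph{attempts}. An attempt starts at a stopping time at which there is a particle in $Q$, lasts for a time $N$, and succeeds if $L^N$ exceeds $b$. By the strong Markov property,
\begin{equation}\label{attempts}
\P\big(\text{$\lceil Ne^{\gamma\sqrt N}\rceil$ successive attempts take place and all fail}\big)\le e^{-N}.
\end{equation}

\subsection{Lower bound on the crossing time}

Fix levels $a'<a$, and let $\Lambda>0$ be a bound on $\|\nabla\F\|$ within distance $1$ of $K_{a'}$. Call a removal \emph{deep} if the removed particle has fitness less than $a'$. While some particle is below level $a'$, every birth causes a deep removal. We first show that there are very few deep removals as long as most of the population stays above level $a$.

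\begin{lem}\label{lem:deep}
There is $\delta_1>0$, depending only on $d$ and on a positive lower bound $\omega$ for $(a-a')/\Lambda$, with the following property. Suppose that all particles start in $K_a$. Fix $\gamma>0$, and let
\[
\vartheta=\inf\{t\ge0:\mu^N_t(\F<a)>\delta_1\},\qquad k_N=\sqrt{N/\log N}.
\]
With probability tending to $1$, no time interval of length $N$ contains more than $k_N$ deep removals that occur before time $\vartheta\wedge e^{\gamma\sqrt N}$.
\end{lem}

\begin{proof}
We use an induction on scales. Let $r_0=\min(1/2,\omega/19)$. For a small $t_0>0$, set $\delta_1=t_0/16$ and
\[
t_j=2^{-j}t_0,\qquad r_j=2^{-j/4}r_0,\qquad a_0=a,\qquad a_{j+1}=a_j-3\Lambda r_j .
\]
Then $a_j\ge a-19\Lambda r_0\ge a'$ for all $j$. Let $J$ be the first index with $t_J\le N^{-1/4}$.

A \emph{window of scale $j$} is an interval $I=[kt_j,(k+2)t_j]$, with $k\in\N_0$. Consider the descendants at the end of $I$, of either colour, of the $N$ particles that are blue at its start. Call one of them a \emph{wanderer} if, during $I$, its ancestral path moves further than $r_j$ from its position at the start of $I$. Let $Y(I)$ be the number of wanderers.

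\medskip\noindent\textbf{Step 1: Wanderers are rare.}
Let $Z$ be the number of descendants of one particle after time $2t_j$, and let $Y_1\le Z$ be the number of wanderers among them. Let $\alpha_j=\frac12\log(1/(4t_j))$, which is at least $1$ for small $t_0$. Since $\P(Z=k)\le(2t_j)^{k-1}$, we have $\E e^{2\alpha_jZ}\le1/(2t_j)$. The many-to-one formula gives
\[
\P(Y_1>0)\le2d\,e^{2t_j}\exp\Big(-\frac{r_j^2}{8dt_j}\Big),\qquad\text{where }\ \frac{r_j^2}{t_j}=\frac{2^{j/2}r_0^2}{t_0}.
\]
If $t_0$ is small enough in terms of $d$ and $r_0$, the Cauchy--Schwarz inequality yields $\E e^{\alpha_jY_1}\le1+t_j^{10}$ for all $j$. Hence, conditionally on the history up to the start of $I$,
\begin{equation}\label{wander}
\E e^{\alpha_jY(I)}\le\exp(Nt_j^{10}).
\end{equation}

Call a window $I$ of scale $j$ \emph{good} if
\begin{enumerate}
\item[(i)] there are at least $Nt_j/2$ removals in the first half of $I$;
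\item[(ii)] the $\lfloor Nt_j/16\rfloor$ least fit blue particles at the start of $I$ have at most $Nt_j/4$ descendants at its end;
\item[(iii)] $Y(I)\le Nt_j/32$.
\end{enumerate}
For small $t_0$, each condition fails with probability at most $e^{-cNt_j}$. For (i) this is a Poisson tail bound, for (ii) it follows from $\E e^Z\le e^2$, and for (iii) it follows from \eqref{wander}. Since $Nt_J\ge N^{3/4}/2$ for large $N$, with probability tending to $1$ all windows of scales $j\le J$ that start before $e^{\gamma\sqrt N}$ are good. We work on this event in Step 2.

\medskip\noindent\textbf{Step 2: The induction.}
Let $\vartheta'=\vartheta\wedge e^{\gamma\sqrt N}$. We claim that, for $j\le J$,
\begin{equation}\label{induct}
\text{at every time $t<\vartheta'$, at most $Nt_j/16$ blue particles have fitness below $a_j$.}
\end{equation}
For $j=0$ this holds by the definition of $\vartheta$. Assume it for some $j\le J$, and call a time $s$ \emph{clean} if $L^N_s\ge a_j-\Lambda r_j$. Time $0$ is clean.

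If a window of scale $j$ starts before $\vartheta'$, its first half contains a clean time. Otherwise, each particle removed in the first half has fitness below $a_j-\Lambda r_j$. It is then either a wanderer, or a descendant of a particle whose fitness was below $a_j$ at the start of the window. By \eqref{induct} and (i)--(iii), this gives $Nt_j/2\le Nt_j/4+Nt_j/32$, which is false.

Consequently, each $t<\vartheta'$ lies in a window $I$ of scale $j$ which contains a clean time $s\le t$. Consider a particle which is blue at time $t$, or is removed at time $t$, and has fitness below $a_{j+1}$. Its ancestral path has moved by more than $2r_j$ between times $s$ and $t$, so it is a wanderer of $I$. By (iii), this proves \eqref{induct} for $j+1$. Taking $j=J$, we also see that every deep removal before $\vartheta'$ removes a wanderer of a window of scale $J$ which contains the time of the removal.

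\medskip\noindent\textbf{Step 3: Counting deep removals.}
The windows of scale $J$ that meet an interval of length $N$ lie in a run of $CN^{5/4}$ consecutive windows. By Step 2, it suffices to bound the sum of $Y(I)$ over each such run. Split the run into two families of non-overlapping windows. For each family, \eqref{wander} gives
\[
\E\exp\Big(\alpha_J\sum_IY(I)\Big)\le\exp\big(CN^{5/4}\cdot N\cdot N^{-5/2}\big)\le2 .
\]
Since $\alpha_J\ge c\log N$, the sum over the run exceeds $k_N$ with probability at most $4e^{-\alpha_Jk_N/2}\le4\exp(-c\sqrt{N\log N})$. A union bound over the at most $CN^{1/4}e^{\gamma\sqrt N}$ runs completes the proof.
\end{proof}

The next proof uses an exponential weight of the kind introduced by Agmon \cite{Agmon} for Schr\"odinger operators. Here the role of the potential is played by a penalty on deep removals.

\begin{prop}\label{prop:lower}
Suppose that $K_{a'}\subset C_0\cup C_1\cup\dots\cup C_q\cup\Sigma$, where these sets are closed and disjoint, $C_0$ is compact, $C_1,\dots,C_q$ are thin, and $\Sigma\ne\emptyset$. Let $\gamma_*$ be the least sum of distances between consecutive sets along a sequence of these sets leading from $C_0$ to $\Sigma$. Start all particles in $C_0\cap K_a$, let $\zeta$ be the first time at which a blue particle is in $\Sigma$, and let $\vartheta$ be as in Lemma~\ref{lem:deep}. Then, for every $\gamma\in(0,\gamma_*)$,
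\[
\P\big(\zeta\le\vartheta\wedge e^{\gamma\sqrt N}\big)\to0 .
\]
\end{prop}

\begin{proof}
\textbf{Step 1: The weight.}
Choose $r>0$ and $\kappa\in(0,1/2)$ so small that $\dist(C_0,\Sigma)>2r$ and
\[
\gamma':=\sqrt{1-2\kappa}\,\big(\gamma_*-7r(q+1)\big)>\gamma .
\]
Write $C^r$ for the closed $r$-neighbourhood of a set $C$. Let $g_0(x)$ be the least sum of distances between consecutive sets along a sequence which starts with $C_0^{3r}$, passes through some of the sets $C_l^{3r}$, and ends with $\{x\}$. This function is $1$-Lipschitz and is constant on each $C_l^{3r}$. Mollifying $g_0\wedge\gamma_*$ at scale $r$ gives a smooth function $g\ge0$ with $\|\nabla g\|\le1$ and $|\Delta g|\le C$. It is constant on each $C_l^{2r}$, it vanishes on $C_0^{2r}$, and $g\ge\gamma_*-7r(q+1)$ on $\Sigma$.

By \eqref{thin}, there is a smooth function $\psi>0$, constant outside a compact set, with $\Delta\psi+\psi\le-c_0\psi$ on $C_1\cup\dots\cup C_q$ for some $c_0>0$. Let
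\[
\theta=\sqrt{(1-2\kappa)N},\qquad\varphi=\psi e^{\theta g}.
\]
Then
\begin{equation}\label{weight}
\Delta\varphi\le(\theta^2+C\theta+C)\varphi\ \text{ on }\R^d,\qquad\Delta\varphi+\varphi\le-c_0\varphi\ \text{ on }C_1\cup\dots\cup C_q .
\end{equation}

\medskip\noindent\textbf{Step 2: A supermartingale.}
Fix a time $s$ on the grid $N^{-1}\N$, and work on $\{s<\zeta\}$. Call a blue particle at time $t\ge s$ \emph{marked} if its ancestor at time $s$ was in $C_0^{2r}$ and its ancestral path avoided $C_0$ during $[s,t]$. Let $Z_t$ be the sum of $\varphi$ over the positions of the marked particles, and let $\mathcal N_t$ be the number of deep removals in $(s,t]$. We claim that, for large $N$,
\[
M_t=e^{c_0(t-s)}\kappa^{\mathcal N_t}Z_t,\qquad\text{stopped at }\zeta,
\]
is a supermartingale. Removals and losses of marks only decrease $Z$, so we may ignore their effect on $Z$ when bounding the drift.

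If $L^N_t\ge a'$, then all marked particles are in $C_1\cup\dots\cup C_q$, and a birth does not change $\mathcal N$. The drift of $M$ is non-positive by the second bound in \eqref{weight}. If $L^N_t<a'$, then every birth increases $\mathcal N$ by one. By the first bound in \eqref{weight}, the drift is at most
\[
\big(c_0+\theta^2+C\theta+C-(1-\kappa)N+\kappa\big)M_t\le\big(C\sqrt N-\kappa N\big)M_t\le0 .
\]
This proves the claim. Since $M_s\le CN$ and $M\ge0$, for every $y>0$,
\begin{equation}\label{maximal}
\P\Big(s<\zeta,\ \sup_{s\le t\le\zeta}M_t\ge y\Big)\le CN/y .
\end{equation}

\medskip\noindent\textbf{Step 3: Conclusion.}
We may assume that the conclusion of Lemma~\ref{lem:deep} holds. We may also assume that, in each grid interval that starts by time $e^{\gamma\sqrt N}$, the ancestral path of every blue particle stays within $r$ of its position at the start of the interval. By the many-to-one formula, this fails with probability at most $CN^2e^{\gamma\sqrt N-cN}$.

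Suppose that $\zeta\le\vartheta\wedge e^{\gamma\sqrt N}$, and follow the ancestral path of a particle that reaches $\Sigma$ at time $\zeta$. Let $s$ be the first grid time strictly after its last visit to $C_0$. Then $s<\zeta$, and the path is in $C_0^{2r}$ at time $s$, so it is marked throughout $[s,\zeta]$. At time $t=\zeta\wedge(s+N)$ we have $\mathcal N_t\le k_N+1$. Either the path is in $\Sigma$ at that time, or $t-s=N$. For large $N$, in both cases,
\[
M_t\ge c\,\kappa^{k_N}\min\big(e^{\gamma'\sqrt N},e^{c_0N}\big)=c\,\kappa^{k_N}e^{\gamma'\sqrt N}.
\]
Summing \eqref{maximal} over the grid times $s\le e^{\gamma\sqrt N}$, we see that this has probability at most
\[
CN^2\kappa^{-k_N}e^{-(\gamma'-\gamma)\sqrt N},
\]
which tends to $0$ because $k_N=o(\sqrt N)$.
\end{proof}

\subsection{Leaving the steady state}

\begin{lem}\label{lem:stay}
Let $U$ be a stable steady state and let $\delta>0$. There is $n$ such that, if an $n$-solution $u$ on an interval $[0,T]$ does not charge $V$ and satisfies $\dd(u_0,U)\le1/n$, then $\dd(u_t,U)<\delta$ for all $t\le T$.
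\end{lem}

\begin{proof}
We may assume that $\delta\le\delta_0$. If the statement fails, then for each $n$ there is such an $n$-solution $u^n$ with a first time $t_n$ at which $\dd(u^n_{t_n},U)\ge\delta$. A subsequence of the translates $u^n_{t_n+\cdot}$ converges to a solution $u$. Either $u$ is ancient, or it is defined on some $[-t_\infty,0]$ and $u_{-t_\infty}=U$, in which case we extend it by $U$ to earlier times. We obtain an ancient solution which does not charge $V$, stays within $\delta$ of $U$, and has $\dd(u_0,U)=\delta$. This contradicts stability.
\end{proof}

\begin{lem}\label{lem:leave}
Let $(U,\ell)$ be a stable steady state. There is $\delta_2>0$ such that, for every $b>\ell$ and all large $n$, no $n$-solution on $[-n,n]$ with $L(u_0)\ge b$ stays within $\delta_2$ of $U$.
\end{lem}

\begin{proof}
Choose $b_0>\ell$ such that, for each viable component $C$ and each $a\in[\ell,b_0]$, the set $C\cap\Omega_a$ is connected and has principal eigenvalue less than $1$. Choose $\delta_2\le\delta_0$ so that $\dd(\mu,U)\le\delta_2$ implies $L(\mu)<b_0$. If the statement fails, Lemma~\ref{lem:compact}(a) gives an entire solution which stays within $\delta_2$ of $U$ and has $L(u_0)\ge b$. In particular $u_0\ne U$. By stability, $u_t(C)>0$ for some $t$ and some viable $C$.

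By Lemma~\ref{lem:basic}(a), there is $a$ with $\max(\ell,L(u_t))<a<b_0$ and $u_t(C\cap\Omega_a)>0$. We have $L(u_s)\le a$ for $s$ near $t$, so $u$ charges $C\cap\Omega_{b_0}$ just after time $t$, by Lemma~\ref{lem:basic}(b). Since $L(u_s)\le b_0$ for all $s$, this contradicts the last assertion of that lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exit}]
The statement about $d=1$ is part of Theorem~\ref{thm:stable}. The case $V=\emptyset$ follows from Lemmas~\ref{lem:stay} and~\ref{lem:compact}(b). Assume now that $V\ne\emptyset$.

For the lower bound, let $0<\gamma<\Gamma$. Take $a'<a<\ell$, with $a'$ close to $\ell$. Let $C_0$ be the component of $K_{a'}$ containing $D$, let $C_1,\dots,C_q$ be those containing the barren components, and let $\Sigma\supset V$ be the union of the others. By Section~\ref{sec:level}, the hypotheses of Proposition~\ref{prop:lower} hold, with $\gamma_*>\gamma$.

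Since $U$ gives no mass to the closed set $\{\F\le a\}$, there is $\delta'\le\delta$ such that $\dd(\mu,U)<\delta'$ implies $\mu(\F<a)\le\delta_1$. Take $n$ from Lemma~\ref{lem:stay}, applied with $\delta'$. For large $N$, on $\mathcal G_n$, we have $\dd(\mu^N_t,U)<\delta'$ for all $t<\zeta\wedge e^{c_nN}$. Hence both $\vartheta$ and $T_\delta$ are at least $\zeta\wedge e^{c_nN}$. Proposition~\ref{prop:lower} now gives $\P(\zeta\le e^{\gamma\sqrt N})\to0$, and so $\P(T_\delta\le e^{\gamma\sqrt N})\to0$.

For the upper bound, let $\gamma>\Gamma$. Take $\delta\le\delta_2$ so small that $\dd(\mu,U)\le\delta$ implies $\mu(D)>0$. By Section~\ref{sec:level}, there is $b>\ell$ with $\sup_{\overline D}\rho_b<\gamma$. Until time $T_\delta$, we can start an attempt with $Q=\overline D$ at each of the times $N,2N,\dots$ By Lemma~\ref{lem:leave}, on $\mathcal G_n$ with $n$ large, a success at time $t$ implies $T_\delta\le t+n$. By \eqref{attempts}, we conclude that $\P(T_\delta\le2N^2e^{\gamma\sqrt N})\to1$.
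\end{proof}

\begin{rmk}\label{rmk:bees}
Start the Brownian bees from their steady state $U$, and fix $w>0$. The first time at which a particle is at distance $R_\infty+w$ from the origin is $\exp((w+o(1))\sqrt N)$, in probability. This is a hitting time version of the prediction in \cite{SVS}. Indeed, here $V=\emptyset$, so $\mu^N_t$ stays arbitrarily close to $U$ for an exponentially long time. The lower bound then follows from Proposition~\ref{prop:lower} with $C_0=K_{a'}$ and $\Sigma=\{\|x\|\ge R_\infty+w\}$. For the upper bound, there is always a particle near the sphere of radius $R_\infty$ during this time, and we repeat the first requirement in the proof of Proposition~\ref{prop:upper}.
\end{rmk}

\section{Proof of Theorem \ref{thm:select}: The selection principle}\label{sec:select}

We begin with a consequence of Proposition~\ref{prop:upper} which holds for every $\F$ satisfying \eqref{A}.

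\begin{lem}\label{lem:reach}
Suppose that $\Omega_b$ has a component with principal eigenvalue less than $1$. For the $N$-BBM with initial distribution $\pi^N$,
\[
\P\big(L^N_t>b\text{ for some }t\in[N,e^{N^{2/3}}]\big)\to1 .
\]
\end{lem}

\begin{proof}
Fix $R$, and let $\epsilon_R$ be the supremum in Lemma~\ref{lem:pi}. Let $Q=\overline{\B(R)}$, take $\gamma>\sup_Q\rho_b$, and set $k=\lceil Ne^{\gamma\sqrt N}\rceil$. By stationarity and Markov's inequality, with probability at least $1-2\epsilon_R$ there is a particle in $Q$ at $k$ or more of the times $N,2N,\dots,2kN$. Start an attempt at each such time. By \eqref{attempts}, the probability in the statement is at least $1-2\epsilon_R-e^{-N}$ for large $N$. Now let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:select}]
Stability was proved in Theorem~\ref{thm:entire}. Fix a small $\delta>0$ and levels $b_j\in(\ell_j,\ell_{j+1})$, $0\le j<m$. Take $n_1$ from Lemma~\ref{lem:stay}, applied to $U_m$ and $\delta$. Choose $\delta'\le\min(\delta,1/n_1)$ so small that $\dd(\mu,U_j)\le\delta'$ implies $\mu(D_j)>0$ for each $j$. Let
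\[
\mathcal U_j=\{\mu\in\cP:\dd(\mu,U_k)\le\delta'\text{ for some }k\ge j\}.
\]
There is $n\ge n_1$ such that every $n$-solution on $[-n,n]$ satisfies, for $1\le j\le m$,
\begin{equation}\label{progress}
L(u_0)\ge b_{j-1}\ \text{ or }\ u_0\in\mathcal U_j\quad\Longrightarrow\quad u_t\in\mathcal U_j\ \text{ for some }t\in[1,n].
\end{equation}
Otherwise, Lemma~\ref{lem:compact}(a) would give an entire solution contradicting Theorem~\ref{thm:entire}. We work on $\mathcal G_n$. Since $V_m=\emptyset$, once $\mu^N$ has entered $\mathcal U_m$ it stays at distance less than $\delta$ from $U_m$ until time $e^{c_nN}$.

\medskip\noindent\textbf{Step 1: The stationary distribution.}
The component of $\Omega_{b_{m-1}}$ containing $\overline{D_m}$ has principal eigenvalue less than $1$. By Lemma~\ref{lem:reach} and \eqref{progress}, with probability tending to $1$ the stationary process enters $\mathcal U_m$ before time $t=2e^{N^{2/3}}$. Hence $\P(\dd(\mu^N_t,U_m)<\delta)\to1$. The configuration at this deterministic time has law $\pi^N$, and $\delta$ is arbitrarily small. This proves the first assertion.

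\medskip\noindent\textbf{Step 2: The transitions.}
Start from $U_i$, with $i<m$. For small $\delta$ we have $S_\delta\ge T_\delta$, so the lower bound on $S_\delta$ follows from Theorem~\ref{thm:exit}.

For the upper bounds, fix $\eta>0$, and choose the levels above so that $\sup_{\overline{D_j}}\rho_{b_j}<\Gamma_j+\eta$ for $1\le j<m$. Let $\tau_j=\inf\{t\ge N:\mu^N_t\in\mathcal U_j\}$. By Theorem~\ref{thm:exit}, $\P(\tau_i=N)\to1$. By \eqref{progress}, from time $\tau_j$ until time $e^{c_nN}-n$, the gaps between visits to $\mathcal U_j$ have length at most $n$. At any such visit before $\tau_{j+1}$, there is a particle in $D_j$. So between $\tau_j$ and $\tau_{j+1}$ we can start a new attempt, with $Q=\overline{D_j}$ and $b=b_j$, at least once in every $2N$ units of time. By \eqref{progress} again, a success at time $t$ implies $\tau_{j+1}\le t+n$. By \eqref{attempts} and induction on $j$, with probability tending to $1$,
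\[
\tau_{j+1}-\tau_j\le e^{(\Gamma_j+2\eta)\sqrt N}\qquad\text{for }i\le j<m .
\]
Since $S_\delta\le\tau_{i+1}$, this gives the upper bound on $S_\delta$. Summing over $j$ bounds $\tau_m$ and gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:small}: Peaks of arbitrary shape}\label{sec:small}

In this section, solutions, the particle system, $L$ and $\rho_b$ refer to the fitness function $\F_\epsilon=\F(\epsilon\,\cdot)$, which also satisfies \eqref{A}. The sets $\Omega_a$ and $K_a$ still refer to $\F$. The next lemma takes the place of stability. As in Fisher's fundamental theorem of natural selection, the idea is that variation in fitness forces the mean fitness upwards.

\begin{lem}\label{lem:ratchet}
Suppose that $a<a_1$, that $[a,a_1]$ contains no critical value of $\F$, and that $\delta\in(0,1/4)$. For each sufficiently small $\epsilon$ there is $n$ such that every $n$-solution on an interval $[0,T]$ with $L(u_0)\ge a_1$ satisfies $u_t(\F_\epsilon\le a)\le\delta$ for all $t\le T-n$.
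\end{lem}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $[-\infty,a]$, $\chi'>0$ on $(a,a_1)$, and $\chi=1$ on $[a_1,\infty)$. Let $y(t)=\ip{u_t}{\chi(\F_\epsilon)}$. It suffices to prove that $y(t)\ge1-\delta$.

Suppose first that $u$ is a solution, and write $L_t=L(u_t)$. By \eqref{weak} and \eqref{order}, for a.e.\ $t$,
\begin{equation}\label{fisher}
y'(t)\ge-C\epsilon^2+y(t)-\chi(L_t),\qquad\text{and}\qquad y(t)\ge\chi(L_t).
\end{equation}
We claim that $y(t)-\chi(L_t)\ge c\epsilon$ whenever $t\ge1$ and $1-\delta\le y(t)\le1-\delta/4$, with $c$ independent of $\epsilon$. This is clear if $\chi(L_t)\le1/2$. Otherwise $L_t$ lies in a fixed compact subinterval of $(a,a_1)$. Consider the shell
\[
A=\{L_t\le\F_\epsilon\le L_t+c_1\epsilon\}.
\]
Fix $R$ with $\P_0(\|W_1\|>R)\le1/(4e)$. The gradient of $\F$ is bounded away from zero on $\{a\le\F\le a_1\}$. By Taylor's formula, the intersection of $A$ with any ball of radius $R$ therefore lies in a slab of width $C(c_1+\epsilon R^2)$. For $c_1$ and $\epsilon$ small, we get $\sup_x\P_x(W_1\in A)\le1/(2e)$, and so $u_t(A)\le1/2$ by Lemma~\ref{lem:basic}(a). Hence
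\[
y(t)-\chi(L_t)\ge\tfrac12\big(\chi(L_t+c_1\epsilon)-\chi(L_t)\big)\ge c\epsilon,
\]
as claimed.

Fix a small $\epsilon$. By \eqref{fisher}, $y'\ge-C\epsilon^2$ always, and $y'\ge c\epsilon/2$ in the range covered by the claim. It follows that there is $T_1$ such that every solution on $[0,T_1]$ with $y(0)\ge1-\delta/2$ has $y\ge1-3\delta/4$ throughout and $y(T_1)\ge1-\delta/4$. By Lemma~\ref{lem:compact}(a), there is $n\ge T_1$ such that every $n$-solution on $[0,T_1]$ with $y(0)\ge1-\delta/2$ has $y\ge1-\delta$ throughout and $y(T_1)\ge1-\delta/2$. Starting from $y(0)=1$ and iterating proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We may assume that $\eta<1/4$. For the first assertion, choose $a<a_1<\F(p_*)$ such that $[a,a_1]$ contains no critical value and $K_a$ lies within distance $\eta$ of $p_*$. For small $\epsilon$, the set $\epsilon^{-1}\Omega_{a_1}$ has a component with principal eigenvalue less than $1$. By Lemma~\ref{lem:reach}, with probability tending to $1$ the stationary process has $L^N_t>a_1$ for some $t\le e^{N^{2/3}}$. Apply Lemma~\ref{lem:ratchet} from that time on, with $\delta=\eta$. On $\mathcal G_n$, it shows that at least $(1-\eta)N$ particles are in $\epsilon^{-1}K_a$ at time $2e^{N^{2/3}}$. The configuration at this time has law $\pi^N$.

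For the second assertion, let $\ell=\F(p)$ and $w=\dist(p,\Omega_\ell)>0$. Let $r=\min(\eta,w)/4$. Since $p$ is the only critical point at level $\ell$, we have $K_\ell=\{p\}\cup\overline{\Omega_\ell}$. We can therefore choose levels $a'<a<a_1<\ell<b$, with no critical value in $[a,a_1]$, such that
\[
K_{a'}\subset\{x:\|x-p\|\le r\}\cup\{x:\dist(x,\Omega_\ell)\le r\},\qquad\sup_{x\in K_a}\dist(x,\Omega_b)<w+2r .
\]
Let $\delta_1$ be the constant in Lemma~\ref{lem:deep} for $\omega=1$. It is admissible for $\F_\epsilon$ when $\epsilon$ is small, because we may take $\Lambda\le C\epsilon$. Apply Lemma~\ref{lem:ratchet} with $\delta=\min(\delta_1,1/5)$. On $\mathcal G_n$, we have $\vartheta\ge e^{c_nN}-n$, and there is a particle in $\epsilon^{-1}K_a$ at every time up to $e^{c_nN}-n$.

Apply Proposition~\ref{prop:lower} with $q=0$ and
\[
C_0=\{x:\|\epsilon x-p\|\le r\},\qquad\Sigma=\{x:\dist(\epsilon x,\Omega_\ell)\le r\}.
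\]
Here $\gamma_*\ge(w-2r)/\epsilon$ and $T\ge\zeta$. So $\epsilon N^{-1/2}\log T\ge w-3r$ with probability tending to $1$.

Each component of $\Omega_b$ contains a critical point, so there are finitely many of them. For small $\epsilon$, every component of $\epsilon^{-1}\Omega_b$ therefore has principal eigenvalue less than $1$. Hence $\sup_Q\rho_b<(w+2r)/\epsilon$ for $Q=\epsilon^{-1}K_a$. We start attempts at times $N,2N,\dots$, and \eqref{attempts} shows that $\epsilon N^{-1/2}\log T\le w+3r$ with probability tending to $1$.
\end{proof}

\section{Appendix}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
(a) For $k\le n$ and $|t-s|\le n$, we have
\[
|\ip{u^n_t}{\varphi_k}-\ip{u^n_s}{\varphi_k}|\le C_k|t-s|+1/n .
\]
These functionals generate the topology of the compact space $\cP$. The Arzel\`a--Ascoli argument therefore gives a subsequence which converges locally uniformly to a continuous path $u$. (We extend $u^n$ by constants outside its interval.) Along a further subsequence, the measures $\beta^n_t(\diffd x)\,\diffd t$ converge weakly on bounded time intervals. The time marginal of the limit is Lebesgue measure, so the limit has the form $\beta_t(\diffd x)\,\diffd t$. Equation \eqref{weak} passes to the limit for each $\varphi_k$, and it then holds for all $\varphi\in C_c^2$ by density. The statements about open sets follow from the Portmanteau theorem.

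It remains to check \eqref{order}. If $L(u_t)<a$, then upper semicontinuity and locally uniform convergence give an open interval around $t$ on which $L(u^n_s)<a$ for all large $n$. On that interval $\beta^n_s(\Omega_a)=0$ for a.e.\ $s$, so the same holds for $\beta$. Thus, for a.e.\ $t$, we have $\beta_t(\Omega_a)=0$ for every rational $a>L(u_t)$. This is \eqref{order}.

(b) Let $\beta^N_t$ be the point mass at a least fit particle. Then \eqref{order} holds. A birth by a particle at $x$ changes $\ip{\mu^N_t}\varphi$ by $(\varphi(x)-\ip{\beta^N_{t-}}\varphi)/N$. So the error in \eqref{weak} is an increment of a martingale $M^\varphi$ with jumps at most $C_\varphi/N$, whose predictable quadratic variation grows at rate at most $C_\varphi/N$. Bernstein's inequality for martingales gives $c_n>0$ such that, for all $s\ge0$,
\[
\P\Big(\max_{k\le n}\ \sup_{t\le2n}|M^{\varphi_k}_{s+t}-M^{\varphi_k}_s|>\frac1{2n}\Big)\le2ne^{-2c_nN}.
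\]
Summing over the times $s\in n\N_0$ up to $e^{c_nN}$ gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pi}]
Let $X_1,\dots,X_N$ be the positions of the blue particles, and let
\[
\Theta_t=\ip{\mu^N_t}\F-L^N_t\ \ge\ \frac1{2N^2}\sum_{i\ne j}\big|\F(X_i(t))-\F(X_j(t))\big| .
\]
The non-negative process $\max\F-\ip{\mu^N_t}\F$ has drift at most $C_\F-\Theta_t$, where $C_\F=\sup|\Delta\F|$. By localisation and Fatou's lemma, for every initial configuration,
\begin{equation}\label{cesaro}
\limsup_{T\to\infty}\frac1T\int_0^T\E\Theta_t\,\diffd t\le C_\F .
\end{equation}

Fix $\kappa>0$. By \eqref{A}, we have $\F(x+z)=\F(x)+\nabla\F(x)\cdot z+O(\|z\|^2)$, with $\|\nabla\F(x)\|\to\infty$. So there is $R$ such that
\[
\P_x\big(|\F(W_{1/8})-a|\ge\kappa\big)\ge1/2\qquad\text{for all $\|x\|\ge R$ and $a\in\R$.}
\]
Suppose that no blue particle is in $\B(R)$ at time $t$, and follow these $N$ particles until time $t+1/8$. On average, at least $N(N-1)/2$ ordered pairs of them then differ in fitness by at least $\kappa$. There are on average $N/8$ removals in the meantime, and each affects at most $2(N-1)$ pairs. So on average at least $N(N-1)/4$ of these pairs are still blue, and the conditional expectation of $\Theta_{t+1/8}$ is at least $\kappa/16$. By \eqref{cesaro},
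\begin{equation}\label{tight}
\limsup_{T\to\infty}\frac1T\int_0^T\P\big(\mu^N_t(\B(R))=0\big)\,\diffd t\le\frac{16C_\F}\kappa .
\end{equation}

We have $\max_i\F(X_i(t))-L^N_t\le N\Theta_t$. So, for fixed $N$, \eqref{cesaro} and \eqref{tight} show that the time averages of the law of the configuration are tight. The process is Feller, because level sets are null, and so the least fit particle is almost surely unique just before each birth. The Krylov--Bogoliubov theorem therefore gives a stationary distribution.

With probability $e^{-N}$ there is no birth in a unit time interval. Every stationary distribution therefore dominates a measure equivalent to Lebesgue measure on $(\R^d)^N$. Hence no two stationary distributions are mutually singular, which proves uniqueness. Finally, integrating \eqref{tight} over the initial configuration with respect to $\pi^N$, and using Fatou's lemma, gives
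\[
\pi^N\big(\text{no particle is in }\B(R)\big)\le16C_\F/\kappa .
\]
Since $\kappa$ is arbitrary and $R$ does not depend on $N$, the proof is complete.
\end{proof}

\end{document}
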